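\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{example}[equation]{Example}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\Ex}{\mathbb E\,}
\newcommand{\D}{\,\mathrm d}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}

\begin{document}

\title{Moderate and large deviations for random complex zeroes
with non-Gaussian coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
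A Jancovici--Lebowitz--Manificat law with exact constants is proved for the
zeroes of $\sum\xi_kz^k/\sqrt{k!}$, the coefficients being bounded, independent
and identically distributed. Discrete distributions are allowed. Below the
scale of the perimeter, the number of zeroes in a disc obeys a moderate
deviation principle. Above it, the tails are governed by the small deviations
of one coefficient. For random signs, an excess or a deficit of $t$ zeroes then
has probability $4^{-t(1+o(1))}$.
\end{abstract}

\section*{Introduction}

Let $n(R)$ be the number of zeroes of the random entire function
\[
F(z)=\sum_{k=0}^\infty\xi_k\frac{z^k}{\sqrt{k!}}
\]
in the disc $|z|<R$. For complex Gaussian $\xi_k$ its variance is of order $R$
\cite{FH}, and Nazarov, Sodin and Volberg \cite{NSV} proved that
$-\ln\Pr(|n(R)-R^2|>R^\alpha)$ is $R^{2\alpha-1+o(1)}$ for $\frac12<\alpha\le1$
and $R^{3\alpha-2+o(1)}$ for $1\le\alpha\le2$. This is the law found for Coulomb
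systems by Jancovici, Lebowitz and Manificat \cite{JLM}. Ghosh and Nishry
\cite{GN} obtained the constant in the upper part of the second range.
Tsirelson established moderate deviations for the logarithm of a Gaussian
process \cite{Ts1}, and then for smooth linear statistics of the zeroes
\cite{Ts2}.

These proofs are Gaussian in an essential way. In \cite{Ts1}, for instance, the
singularity of the logarithm is smoothed by an independent Gaussian noise
extracted from the process. Random signs contain no such noise. The estimates of
Tao and Vu \cite{TV} (general coefficients) and of Nazarov, Nishry and Sodin
\cite{NNS} (signs) determine $n(R)$ up to $R^{1+\eps}$, an error that exceeds the
whole moderate range. For the related Kac polynomials of degree $N$ with random
signs, Kawada \cite{Ka} recently found the variance of the number of zeroes in
the unit disc, and a polynomial tail bound at the scale $N^{3/4}\sqrt{\ln N}$.

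Here I find the logarithmic asymptotics of both tails of $n(R)$, in both ranges,
for bounded coefficients. The first exponent turns out to be universal. The
second is not: its slope can be any number between $1$ and $3$, and is $1$
whenever the distribution has an atom. (A dichotomy of this kind is pointed out
in \cite{NSV} for perturbed lattices.)

Two ideas are used. In the moderate range, the terms of the series far from the
central one replace the missing noise, since at every scale there are almost $R$
terms of that scale. In the large range, a deviation of $n(R)$ forces the mean
of $\ln|F|$ over the circle to be small. By Szeg\H o's factorization, many
coefficients are then predictable from their predecessors.

\section{Assumptions on the coefficients}

Let $\xi,\xi_0,\xi_1,\dots$ be independent identically distributed complex random
variables such that
\begin{equation}\label{basic}
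\Ex\xi=0\,,\quad\Ex|\xi|^2=1\,,\quad|\xi|\le B\quad\text{for some }B<\infty\,.
\end{equation}
Multiplying $F$ by a unimodular constant, we may suppose that
$\tau=\Ex\xi^2\in[0,1]$. We define
\begin{equation}\label{sigma}
\si^2=\frac1{4\sqrt\pi}\Big(\Ex|\xi|^4-1+\sum_{m=2}^\infty
\frac{1+\tau^{2m}}{m^{3/2}}\Big)>0\,.
\end{equation}

For the large range only, we also need to know how strongly $\xi$ concentrates
near a point. Put
\[
q(u)=-\ln\sup_{b\in\C}\Pr\big(|\xi-b|\le e^{-u}\big)\,.
\]
The additional assumption: there are $\theta>0$, $\nu\in[0,1]$ and $\xi_*\in\C$
such that
\begin{equation}\label{small}
q(u)\sim\theta u^\nu\quad\text{and}\quad
-\ln\Pr\big(|\xi-\xi_*|\le e^{-u}\big)\sim\theta u^\nu\quad\text{as }u\to\infty\,.
\end{equation}

\begin{example}
If $\xi$ has atoms, then \eqref{small} holds with $\nu=0$, and $e^{-\theta}$ is
the mass of the largest atom.
\end{example}

\begin{example}
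If $\xi$ has a bounded density on the real line or on the unit circle, then
$\nu=\theta=1$. If it has a bounded density on $\C$, then $\nu=1$, $\theta=2$.
(Take for $\xi_*$ a Lebesgue point where the density is positive.) Any
$\nu\in(0,1)$ is obtained from a symmetric unimodal distribution on $\R$ with
$\Pr(|\xi|\le e^{-u})=\exp(-u^\nu)$ for large $u$.
\end{example}

\section{The result}

\begin{theorem}\label{A}
Under \eqref{basic} there exist $c,C\in(0,\infty)$ such that for all $R\ge1$ and
$t>0$,
\[
\Pr\big(|n(R)-R^2|\ge t\big)\le C\exp\big(-c\min(t^2/R,\,t)\big)\,.
\]
\end{theorem}

\begin{theorem}\label{B}
Under \eqref{basic}, for either sign,
\[
\ln\Pr\big(\pm(n(R)-R^2)\ge t\big)\sim-\frac{t^2}{2\si^2R}
\qquad\text{as }\frac t{\sqrt R}\to\infty\,,\ \frac tR\to0\,.
\]
\end{theorem}

\begin{theorem}\label{C}
Under \eqref{basic} and \eqref{small}, for either sign,
\[
\ln\Pr\big(\pm(n(R)-R^2)\ge t\big)\sim-\theta c_\nu R\Big(\frac tR\Big)^{1+2\nu}
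\qquad\text{as }\frac tR\to\infty\,,\ \frac t{R^2}\to0\,,
\]
where $c_\nu=\int_{-1}^1\big(\frac{1-x^2}4\big)^\nu\D x$. In particular, $c_0=2$
and $c_1=1/3$.
\end{theorem}

Here are the asymptotics of $-\ln\Pr\big(\pm(n(R)-R^2)\ge t\big)$ in three
cases.
\[
\begin{array}{l|c|c}
\xi & \sqrt R\ll t\ll R & R\ll t\ll R^2\\ \hline
\text{random sign} & \dfrac{\sqrt\pi}{\zeta(3/2)-1}\,\dfrac{t^2}R & t\ln4\\[3mm]
\text{uniform on a circle} & \dfrac{2\sqrt\pi}{\zeta(3/2)-1}\,\dfrac{t^2}R &
\dfrac{t^3}{3R^2}\\[3mm]
\text{uniform on a disc} & \dfrac{2\sqrt\pi}{\zeta(3/2)-2/3}\,\dfrac{t^2}R &
\dfrac{2t^3}{3R^2}
\end{array}
\]

Under \eqref{small}, for $t$ of order $R$ the logarithm of the probability is of
order $-R$. This follows from Theorem \ref{A}, Theorem \ref{C} (with $t/R$
growing arbitrarily slowly) and monotonicity in $t$. I do not find the constant
at this single scale. Unbounded coefficients, including Gaussian ones, are not
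treated.

\section{A process on the circle}

From now on $R$ is large, and $c,C$ are positive constants that depend on the
distribution of $\xi$ and change from line to line. We write
$F^*(z)=F(z)e^{-|z|^2/2}$ and
\begin{gather*}
a_k=e^{-R^2/2}\frac{R^k}{\sqrt{k!}}\,,\qquad x_k=\frac{k-R^2}R\,,\\
X(s)=\sum_k\xi_ka_ke^{ix_ks}=e^{-R^2/2-iRs}F(Re^{is/R})\,,\qquad Y=-iX'\,.
\end{gather*}
The numbers $a_k^2$ are Poisson probabilities. Thus they are log-concave in $k$,
$\sum a_k^2=1$, $\sum x_ka_k^2=0$, and
\begin{gather}
a_k^2=R^{-1}\exp\big(-\tfrac12x_k^2+O(1+|x_k|^3/R)\big)\quad\text{for }|x_k|\le R/2\,,
\label{stirling}\\
\sum_ka_k^2e^{2yx_k}=e^{2\chi(y)}\,,\qquad
|X(s-iy)|=e^{\chi(y)}\,|F^*(Re^{(y+is)/R})|\,.\label{chi}
\end{gather}
Here $\chi(y)=\frac12R^2(e^{2y/R}-1)-Ry\ge0$, and $\chi(y)=y^2(1+O(|y|/R))$ for
$|y|\le R$.

Integrals in $s$ are taken over $[0,2\pi R]$ unless stated otherwise. The
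functions $e^{ix_ks}$ are orthogonal on this interval. We divide it into
$\lceil2\pi R\rceil$ equal \emph{cells} $I$, with midpoints $s_I$. The argument
principle gives
\begin{equation}\label{arg}
n(R)-R^2=\frac1{2\pi}\int\Re\frac YX\D s-\frac12\#\{s\in[0,2\pi R):X(s)=0\}\,,
\end{equation}
zeroes being counted with multiplicity.

Three general inequalities will be needed. First, let
$\Om(s)=(1+\operatorname{dist}(s,2\pi R\mathbb Z))^{-1}$. If a sequence $(c_k)$
consists of a bounded number of monotone pieces, summation by parts gives
\begin{equation}\label{abel}
\Big|\sum c_ke^{ix_ks}\Big|\le C\Big(\sum|c_k|+R\max|c_k|\Big)\Om(s)\,.
\end{equation}
By log-concavity this applies to $a_k^mx_k^l$ restricted to one or two intervals.

Second, the large sieve: for integrable $f$,
\begin{equation}\label{sieve}
\sum_k\frac1{1+x_k^2}\Big|\int f(s)e^{ix_ks}\D s\Big|^2
\le CR\sum_I\Big(\int_I|f|\Big)^2.
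\end{equation}
It follows by duality, since $P=\sum c_k(1+x_k^2)^{-1/2}e^{ix_ks}$ satisfies
$\sum_I\sup_I|P|^2\le C\int(|P|^2+|P'|^2)\le CR\sum|c_k|^2$.

Third, let $Z$ be a function of the coefficients, continuous in the product
topology. Let $\operatorname{osc}_kZ$ be its oscillation when $\xi_k$ runs over
the disc $|\xi_k|\le B$, the other coefficients being fixed. By
\cite[Th.~2]{BBLM} (and a passage to the limit, for infinitely many variables),
\begin{equation}\label{moment}
\|Z-\Ex Z\|_p\le C\sqrt p\,\Big\|\Big(\sum_k(\operatorname{osc}_kZ)^2\Big)^{1/2}\Big\|_p
\quad\text{for }p\ge2\,.
\end{equation}

\section{Exceptional arcs}

For a real set $A$, let $\Theta(A)$ be the sum of $\int_A|\Re(Y/X)|\D s$ and the
number of zeroes of $X$ in $A$. The next lemma bounds $\Theta$ on all unions of
cells at once. Control of the argument by the growth of the function is
classical; compare \cite[Sect.~2]{NSV}.

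\begin{lemma}\label{arcs}
For every $r_0\in[1,R/100]$ there is a random variable $\Sigma\ge0$ such that

(a) $\Ex e^{c\Sigma}\le C\exp(CRe^{-cr_0^2})$;

(b) if $\Sigma<(R/100)^2$, then $\Theta(A)\le C(Nr_0^2+\Sigma)$ for every $N$ and
every union $A$ of $N$ cells;

(c) if $\Sigma\ge(R/100)^2$, then $n(R)\le C\Sigma$.
\end{lemma}

\begin{proof}
For a bounded set $A\subset\C$, let $|A|$ be its area divided by $\pi$, and
$\mu(A)=\pi^{-1}\iint_A|F^*|^2$. The functions
$z^ke^{-|z|^2/2}/\sqrt{\pi k!}$ are orthonormal in $L_2(\C)$. Hence $\mu(A)$ is
the quadratic form, in the coefficients, of a matrix $T$ with $0\le T\le1$ and
trace $|A|$. Thus $\Ex\mu(A)=|A|$ and
\[
\sum_k(\operatorname{osc}_k\mu(A))^2\le C\sum_k\big(|(T\xi)_k|^2+T_{kk}^2\big)
\le C(\mu(A)+|A|)\,.
\]
By \eqref{moment}, $\|\mu(A)-|A|\|_p\le C(\sqrt{p|A|}+p)$. Call $A$
\emph{typical} if $|\mu(A)-|A||<|A|/2$. Taking $p=c|A|$ we get
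\begin{equation}\label{typ}
\Pr(A\text{ is not typical})\le Ce^{-c|A|}\,.
\end{equation}

Let $z_I=Re^{is_I/R}$. Let $r_I$ be the least $r\in\{r_0,2r_0,4r_0,\dots\}$ such
that all the discs $D(z_I,2^lr)$, $l\ge0$, are typical; it is finite a.s. If
$r_I>r_0$, the disc $D(z_I,r_I/2)$ is not typical. Go through these discs in the
order of decreasing radius, and select each one that is disjoint from those
selected before. Let $\Sigma$ be the sum of $r_I^2$ over the selected cells.

(a) Divide the selected discs into those where $\mu$ is too small and those where
it is too large. The union $A$ of one of the two families is not typical and has
$|A|\ge\Sigma/8$. Summing \eqref{typ} over all disjoint families of discs, we get
\[
\Ex e^{c\Sigma}\le C\prod_I\Big(1+\sum_{l\ge0}e^{-c4^lr_0^2}\Big)
\le C\exp(CRe^{-cr_0^2})\,.
\]

(c) Here $r=\max r_I$ satisfies $r^2\le\Sigma$, and $|F|\ge1/2$ at some point of
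the disc $D(0,R+r)$. Also, $|F(z)|\le Ce^{|z|^2}$ everywhere. Jensen's formula
gives $n(R)\le C(R+r)^2\le C\Sigma$.

(b) Now all $r_I\le R/100$. If $r_I>r_0$, then $|z_I-z_{I'}|\le r_{I'}$ for some
selected $I'$, so $I$ lies (modulo $2\pi R$) within distance $4r_{I'}$ of
$s_{I'}$. It is therefore enough to prove, for every $I$ and $r=r_I$, that
\begin{equation}\label{local}
\Theta([s_I-4r,s_I+4r])\le Cr^2\,.
\end{equation}
Since $D(z_I,r)$ is typical, \eqref{chi} gives a complex $s_0$ with
$|s_0-s_I|\le2r$ and $|X(s_0)|\ge1/2$. Since $D(z_I,32r)$ is typical, the
sub-mean value inequality $|F^*(z)|^2\le C\mu(D(z,1))$ and \eqref{chi} give
$|X|\le e^{Cr^2}$ on $D(s_I,14r)$.

Consider the entire functions
$f_\psi(s)=e^{i\psi}X(s)+e^{-i\psi}\overline{X(\bar s)}$. By Jensen's formula,
$f_\psi$ has at most $C(Cr^2-\ln|f_\psi(s_0)|)$ zeroes in $D(s_0,6r)$. The mean of
$\ln|f_\psi(s_0)|$ over $\psi\in[0,2\pi]$ is at least $\ln|X(s_0)|$, so the mean
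number of these zeroes is at most $Cr^2$. On the real line
$f_\psi=2\Re(e^{i\psi}X)$ and $(\arg X)'=\Re(Y/X)$. Hence the mean number of
zeroes of $f_\psi$ on a real interval $A$ is at least $\Theta(A)/\pi$, and
\eqref{local} follows.
\end{proof}

\section{Splitting the series}\label{split}

Fix $p\in[2,R]$ and put
\[
J=\big\lceil\sqrt{6\ln(2R/p)}\,\big\rceil\,,\qquad\eta=e^{-J^2/4}\,.
\]
Let $K_j=\{k:|x_k|<j\}$ for $0\le j<J$, and let $K_J$ contain all $k$. The
\emph{$j$-th block} is $K_{j+1}\setminus K_j$. We introduce
\begin{gather*}
W_j(s)=(X_j(s),Y_j(s))=\sum_{k\in K_j}\xi_ka_ke^{ix_ks}(1,x_k)\in\C^2\,,\\
\de_j^2=\eta^2+\sum_{k\notin K_j}a_k^2\,,\qquad
b_j=\de_j^{-2}\sum_{k\notin K_j}x_ka_k^2\,.
\end{gather*}
In this section $\La_j$ stands for any factor of the form $e^{C(j+1)}$. By
\eqref{stirling} and log-concavity, for $0\le j\le J$,
\begin{equation}\label{scales}
\begin{gathered}
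c(j+1)^{-1}e^{-j^2/2}\le\de_j^2\le Ce^{-j^2/2}\,,\\
\sum_{k\notin K_j}(1+x_k^2)a_k^2\le C(j+1)^2e^{-j^2/2}\,,\qquad
\max_{k\notin K_j}(1+x_k^2)^2a_k^2\le\frac{\La_j}Re^{-j^2/2}\,.
\end{gathered}
\end{equation}
In particular, $\de_j/\de_{j+1}\le\La_j$ and $|b_j|\le\La_j$.

Let $\zeta,\zeta_0,\zeta_1,\dots$ be independent standard complex Gaussian
variables. For $j<J$ let $G_j$ be the sum of $\zeta_ka_k(1,x_k)$ over the $j$-th
block, and let $G_J=(\eta\zeta,0)$. We smooth the integrand of \eqref{arg} by
these vectors. Namely, for $W\in\C^2$ let $\phi_j(W)$ be the expectation of the
function $(U,V)\mapsto\Re(V/U)$ at the point $W+G_j+\dots+G_J$. Then
\begin{equation}\label{mart}
\phi_j(W)=\Ex\phi_{j+1}(W+G_j)\,.
\end{equation}
Regression of the second coordinate on the first, and the identity
$\Ex(U+\zeta)^{-1}=(1-e^{-|U|^2})/U$, give
\begin{equation}\label{phi}
\phi_j(\de_jU,\de_jV)=\Re\frac VU\,\big(1-e^{-|U|^2}\big)+b_je^{-|U|^2}\,.
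\end{equation}
Our approximations to $n(R)-R^2$ are
\[
\Phi_j=\frac1{2\pi}\int\phi_j(W_j(s))\D s\,.
\]
Note that $\Phi_0=Rb_0=0$.

\begin{proposition}\label{approx}
For $0\le j\le J$, with probability at least $1-Ce^{-p}$,
\[
|n(R)-R^2-\Phi_j|\le C\big(e^{-j}+(p/R)^{1/4}\big)\sqrt{pR}\,.
\]
\end{proposition}

The proof follows three lemmas. They use the weight
\[
\om(U,V)=\frac{\sqrt{1+|U|^2+|V|^2}}{1+|U|^2}\,.
\]
It satisfies $|\nabla^m\om|\le C\om$ for $m\le3$, and
\begin{equation}\label{weight}
\om(W+W')\le C\om(W)(1+|W'|)^3\,,\qquad\om(\alpha W)\le\alpha\om(W)\quad(\alpha\ge1)\,.
\end{equation}
The derivatives of orders $1,2,3$ of the right-hand side of \eqref{phi} are
bounded by $\La_j\om$. We put
\[
\ell_{j,I}=\int_I\om(W_j/\de_j)\D s\,,\qquad L_j=\sum_I\ell_{j,I}\,,\qquad
H_j^2=\sum_I\ell_{j,I}^2\,.
\]
Roughly, $L_j$ counts the approaches of the curve $X_j$ to within $\de_j$ of the
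origin. By the Cauchy--Schwarz inequality, $L_j\le C\sqrt R\,H_j$.

\begin{lemma}\label{length}
For all values of the coefficients, $H_j^2\le\La_j(L_j+\de_j^2R)$.
\end{lemma}

\begin{proof}
Let $A_I$ be the maximum of $|X_j|$ on $D(s_I,2)$. The sub-mean value inequality,
Parseval's identity and \eqref{chi} give $\sum A_I^2\le CR$.

Let $f$ be the real or the imaginary part of $X_j/\de_j$ on $\R$. It extends
analytically to $D(s_I,2)$, where $|f|\le A_I/\de_j$. By Jensen's formula, the
number of solutions of $f=y$ in $I$ is
\[
N(y)\le C\big(\ln(A_I/\de_j+|y|)-\ln|f(s_I)-y|\big)\,.
\]
Since $\int_\R\ln|x-y|\,(1+y^2)^{-1}\D y=\pi\ln|x+i|\ge0$ for real $x$, we get
\[
\int_I\frac{|f'|}{1+f^2}\D s=\int_\R\frac{N(y)}{1+y^2}\D y\le C\ln(2+A_I/\de_j)\,.
\]
Now $\om\le1+|V|/(1+|U|^2)$ and $|Y_j|=|X_j'|$, so
$\ell_{j,I}\le C\ln(2+A_I/\de_j)$. If $\de_jA_I\le1$, this gives
$\ell_{j,I}^2\le\La_j\ell_{j,I}$. Otherwise it gives
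$\ell_{j,I}^2\le\La_j\de_j^2A_I^2$. We sum over $I$.
\end{proof}

\begin{lemma}\label{step}
Let $j<J$, let $g:\C^2\to\R$ be smooth with $|\nabla^mg|\le\om$ for $m=1,2,3$, and
let $\bar g(W)=\Ex g((W+G_j)/\de_{j+1})$. Then
\[
\Big\|\int g(W_{j+1}/\de_{j+1})\D s-\int\bar g(W_j)\D s\Big\|_p
\le\La_j\big(\sqrt p\,\|H_{j+1}\|_p+\|H_j\|_p\big)\,.
\]
\end{lemma}

\begin{proof}
Denote the first integral by $Z$, and its conditional expectation given
$(\xi_k)_{k\in K_j}$ by $Z'$. Below, $k$ runs over the $j$-th block. The vectors
$u_k=a_k(1,x_k)/\de_{j+1}$ satisfy $(1+x_k^2)|u_k|^2\le\La_j/R$ and
$\sum|u_k|^2\le\La_j$, by \eqref{scales}.

Let $f_1,f_2$ be the Wirtinger derivatives $\partial_Ug,\partial_Vg$ evaluated at
$W_{j+1}(s)/\de_{j+1}$. Taylor's formula and \eqref{weight} give
\[
\operatorname{osc}_kZ\le C|u_k|\sum_{l=1,2}\Big|\int f_le^{ix_ks}\D s\Big|
+\La_j|u_k|^2L_{j+1}\,.
\]
By \eqref{sieve},
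$\sum(\operatorname{osc}_kZ)^2\le\La_j(H_{j+1}^2+L_{j+1}^2/R)\le\La_jH_{j+1}^2$.
Applying \eqref{moment} conditionally, we get
$\|Z-Z'\|_p\le\La_j\sqrt p\,\|H_{j+1}\|_p$.

To compare $Z'$ with $\int\bar g(W_j)\D s$, fix $s$ and $W_j(s)$. First replace the
coefficients of the block, one by one, by Gaussian variables with the same second
moments (Lindeberg's method). By \eqref{weight}, the conditional expectation of
$g$ changes by at most
\[
\La_j\om(W_j/\de_j)\sum|u_k|^3\le\La_jR^{-1/2}\om(W_j/\de_j)\,.
\]
The resulting Gaussian vector has the same Hermitian covariance as
$G_j/\de_{j+1}$, but it also has the pseudo-covariance
$\tau\sum u_k^{\top}u_ke^{2ix_ks}$. By \eqref{abel}, its norm is at most
$\La_j\Om(2s)$. Interpolating linearly between the two covariances, we change
the expectation of $g$ by at most $\La_j\Om(2s)\om(W_j/\de_j)$. Integration in $s$
gives
\[
\Big|Z'-\int\bar g(W_j)\D s\Big|\le\La_j\sum_I\ell_{j,I}
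\big(R^{-1/2}+\sup_I\Om(2s)\big)\le\La_jH_j\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{near}
$\|L_j\|_p\le\La_j(p+e^{-j^2/6}R)$ for $0\le j\le J$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{contract}
\Ex\om\big((W+G_j)/\de_{j+1}\big)\le Ce^{-j/3}\om(W/\de_j)\,.
\end{equation}
For bounded $j$ this follows from \eqref{weight}. For large $j$,
$\eps=\de_{j+1}/\de_j\le C\sqrt{j+1}\,e^{-j/2}\le1/2$. Write $W/\de_j=(U,V)$ and
$G_j/\de_j=(G,G')$. Then $\Ex|G|^2=1-\eps^2$ and $\Ex|G'|^2\le C(j+1)^3$, whence
$\Ex(|G'|\mid G)\le C(j+1)^2(1+|G|)$. The left-hand side of \eqref{contract} is
\[
\eps\,\Ex\frac{\sqrt{\eps^2+|U+G|^2+|V+G'|^2}}{\eps^2+|U+G|^2}
\le C\eps(j+1)^2(1+|U|+|V|)\,\Ex\frac{1+|G|}{\eps^2+|U+G|^2}\,.
\]
The last expectation is at most $C\ln(2/\eps)/(1+|U|^2)$; to see this, consider
separately the region $|U+G|<(1+|U|)/4$ and its complement. This proves
\eqref{contract}.

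Let $l_j=\|L_j\|_p$, which is finite. Lemma \ref{step} for $g=c\om$, Lemma
\ref{length} and \eqref{contract} give
\[
l_{j+1}\le Ce^{-j/3}l_j+\La_j\big(\sqrt{pl_{j+1}}+\sqrt{l_j}+\de_j\sqrt{pR}\big)\,.
\]
By the inequality of arithmetic and geometric means,
\[
l_{j+1}\le Ce^{-j/3}l_j+\La_j(p+e^{-j^2/2}R)\,.
\]
Since $l_0=2\pi R$ and $j^2/6+j/3=(j+1)^2/6-1/6$, induction gives
$l_j\le e^{C_1(j+1)}(p+e^{-j^2/6}R)$ if $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{approx}}]
By Lemmas \ref{length} and \ref{near},
$\|H_j\|_p\le\La_j(\sqrt p+e^{-j^2/12}\sqrt R)$. By \eqref{mart} and Lemma
\ref{step}, $\|\Phi_{j+1}-\Phi_j\|_p\le\La_j(p+e^{-j^2/12}\sqrt{pR})$. Summing,
\begin{equation}\label{sum}
\|\Phi_J-\Phi_j\|_p\le\La_Jp+Ce^{-j}\sqrt{pR}\,.
\end{equation}

It remains to compare $\Phi_J$ with \eqref{arg}. We have $W_J=(X,Y)$, $\de_J=\eta$
and $b_J=0$. With $(U,V)=(X,Y)/\eta$, the two integrands differ by
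$\Re(V/U)e^{-|U|^2}$. Call a cell \emph{bad} if $|U|<1$ somewhere in it. On the
other cells $X$ has no zeroes, and the difference is at most $C\om$. On a bad
cell, either $|U|\le2$ throughout, or $|U|$ passes from $1$ to $2$. In both cases
$\ell_{J,I}\ge c$. Thus the union $A$ of the bad cells has at most $CL_J$ cells,
and
\[
|n(R)-R^2-\Phi_J|\le CL_J+\Theta(A)\,.
\]

By the choice of $J$, $\|L_J\|_p\le\La_Jp$. Apply Lemma \ref{arcs} with $r_0=CJ$,
so that $Re^{-cr_0^2}\le p$. With probability at least $1-Ce^{-p}$ we have
$L_J\le\La_Jp$ and $\Sigma\le Cp<(R/100)^2$, and then
$|n(R)-R^2-\Phi_J|\le\La_Jp$. We add \eqref{sum}, using Markov's inequality, and
note that $\La_J\le C(R/p)^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{A}}]
Proposition \ref{approx} for $j=0$ gives
$\Pr(|n(R)-R^2|>C\sqrt{pR})\le Ce^{-p}$ for $2\le p\le R$. This settles
$t\le C_1R$, for any fixed $C_1$. Lemma \ref{arcs} for $r_0=1$ and \eqref{arg} give
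$|n(R)-R^2|\le C(R+\Sigma)$, so the probability is at most $Ce^{CR-ct}$. This
settles $t\ge C_1R$ if $C_1$ is large. Bounded values of $R$ are covered by the
monotonicity of $n(R)$.
\end{proof}

\section{Asymptotic variance}

In this section and the next, $j\ge1$ is fixed, $R\to\infty$ and $p/R\to0$.
Constants may depend on $j$. We write $W,\phi$ for $W_j,\phi_j$, and $k$ runs over
$K_j$. There are $O(R)$ such $k$, with $a_k=O(R^{-1/2})$ and $x_k=O(1)$.

Let $\gamma$ be the standard normal density on $\R$. Then $b_j\to0$ and
$\de_j^2\to\de^2=1-\int_{-j}^j\gamma>0$. By \eqref{phi}, $\phi$ converges with all
its derivatives, locally uniformly, and
\begin{equation}\label{growth}
|\nabla^m\phi(W)|\le C_m(1+|W|)\quad\text{for }m\ge0\,.
\end{equation}
Also, $\phi$ is invariant under conjugation and under multiplication of $W$ by
unimodular numbers. In particular, it is even.

\begin{lemma}\label{variance}
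$\Ex\Phi_j=O(\ln R)$ and $R^{-1}\Ex\Phi_j^2\to\si_j^2$, where $\si_j\to\si$ as
$j\to\infty$.
\end{lemma}

The calculation is of a known type. See \cite{BF} for its Gaussian part, and
\cite{BCP}, \cite{Ka} for the role of the fourth cumulant.

\begin{proof}
Define $W^\circ$ like $W$, using Gaussian coefficients with the same second
moments as $\xi$. Let $W^\bullet=G_0+\dots+G_{j-1}$ be the circular version. By
\eqref{mart}, $\Ex\phi(W^\bullet)=b_0=0$. By \eqref{abel} and interpolation of
covariances, $\Ex\phi(W^\circ(s))=O(\Om(2s))$.

\emph{Reduction to Gaussian coefficients.} Let $\partial_k,\bar\partial_k$ be the
Wirtinger derivatives with respect to the $k$-th coefficient. Let $\kappa_{ab}$ be
the joint cumulant of $a$ copies of $\xi$ and $b$ copies of $\bar\xi$, and
\[
\mathcal C_m=\sum_k\sum_{a+b=m}\frac{\kappa_{ab}}{a!\,b!}\,
\partial_k^a\bar\partial_k^b\,.
\]
For $f=\phi(W(s))\phi(W(s'))$, and also for $f=\phi(W(s))$, we have uniformly in
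$s,s'$
\begin{equation}\label{edge}
\Ex f=\mathbb E^\circ\big(1+\mathcal C_3+\mathcal C_4+\tfrac12\mathcal C_3^2\big)f
+O(R^{-3/2})\,,
\end{equation}
where $\mathbb E^\circ$ refers to the Gaussian coefficients. This Edgeworth
expansion needs only \eqref{growth}. Indeed, by Taylor's formula, replacing $\xi_k$
by its Gaussian counterpart produces the $k$-th terms of
$\mathcal C_3+\mathcal C_4$ and an error $O(R^{-5/2})$. We replace the coefficients
one by one, and then do the same once more inside the correction terms.

Express $\mathcal C_m$ through derivatives in the two arguments $W(s),W(s')$. The
coefficients are sums $\sum_ka_k^mx_k^le^{ix_k(hs+h's')}$ with integers $h,h'$ such
that $h+h'\equiv m\pmod2$. By \eqref{abel} they are
$O(R^{1-m/2}\Om(hs+h's'))$. Unless $h=h'=0$, the mean of $\Om(hs+h's')$ over $s,s'$
is $O(R^{-1}\ln R)$. The case $h=h'=0$ does not occur for $m=3$. The same argument
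with one point $s$ gives $\Ex\Phi_j=O(\ln R)$.

In the double integral for $\Ex\Phi_j^2$, all the corrections in \eqref{edge}
therefore contribute $o(R)$, except the part of $\mathcal C_4$ with $h=h'=0$. This
part is
\[
\frac\kappa4\sum_k\big(\mathcal D_k^2+4\mathcal D_k\mathcal D_k'+\mathcal D_k'^2\big)\,,
\qquad\kappa=\kappa_{22}=\Ex|\xi|^4-2-\tau^2\,,
\]
where $\mathcal D_k,\mathcal D_k'$ are $\partial_k\bar\partial_k$ acting on the first
and on the second factor. Outside a set of pairs $(s,s')$ of measure $o(R^2)$, the
vectors $W^\circ(s),W^\circ(s')$ are asymptotically independent copies of
$W^\bullet$. Since $\Ex\phi(W^\bullet)=0$, the contribution to $\Ex\Phi_j^2$ is
$\kappa R^2\sum_k(\Ex\mathcal D_k\phi(W^\bullet))^2+o(R)$.

The limit of $\phi(U,V)$ is $\partial_y\mathcal L(U+yV)|_{y=0}$, where $y$ is real
and $\mathcal L(U)=\Ex\ln|U+\de\zeta|$. In the limit, $U+yV+\de\zeta$ for
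$(U,V)=W^\bullet$ is circular Gaussian with variance $1+O(y^2)$. Since
$\partial\bar\partial\ln|z|$ is $\pi/2$ times the unit mass at $0$, we have
$\Ex\mathcal D_k\mathcal L(U+yV)=\frac12a_k^2(1+yx_k)^2(1+O(y^2))$. Hence
$\Ex\mathcal D_k\phi(W^\bullet)=x_ka_k^2+o(1/R)$, and the contribution is
$\kappa R\int_{-j}^jx^2\gamma^2(x)\D x+o(R)$.

\emph{The Gaussian term.} By \eqref{abel}, the cross-covariances of $W^\circ(s)$
and $W^\circ(s')$ are $O(\Om(s-s')+\Om(s+s'))$. Expand in these cross-covariances.
The linear term vanishes because $\phi$ is even, so
\[
\big|\operatorname{Cov}\big(\phi(W^\circ(s)),\phi(W^\circ(s'))\big)\big|
\le C\big(\Om^2(s-s')+\Om^2(s+s')\big)\,.
\]
Thus we may pass to the limit near the diagonal and near the antidiagonal by
dominated convergence.

Let $s/R$ tend to a point outside $\pi\mathbb Z$, and fix $u$. The pair
$(W^\circ(s),W^\circ(s-u))$ tends to a circular Gaussian pair with
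cross-covariances $\int_{-j}^jx^le^{ixu}\gamma(x)\D x$, $l=0,1,2$. The pair
$(W^\circ(s),\overline{W^\circ(u-s)})$ tends to such a pair with cross-covariances
multiplied by $\tau$. Denote the multiplier, $1$ or $\tau$, by $\beta$, and the
limiting covariance of the two values of $\phi$ by $v_\beta(u)$. The Gaussian term
is then $\frac R{2\pi}\int_\R(v_1+v_\tau)\D u+o(R)$.

Put $\rho(u)=\int_{-j}^je^{ixu}\gamma(x)\D x$. For the limiting pair, the
correlation coefficient of $U+yV+\de\zeta$ and $U'+y'V'+\de\zeta'$ (with
independent $\zeta,\zeta'$) is
\[
r=\beta\big(\rho-i(y+y')\rho'-yy'\rho''\big)\big(1+O(y^2)\big)\big(1+O(y'^2)\big)\,.
\]
The covariance of the logarithms of their moduli is
$\frac14\sum_{m\ge1}|r|^{2m}/m^2$ \cite[Lemma 3.5.2]{HKPV}. Applying
$\partial_y\partial_{y'}$ at zero, and then integrating by parts, we get
\[
v_\beta=\sum_{m\ge1}\frac{\beta^{2m}}{2m}\rho^{2m-2}(\rho'^2-\rho\rho'')\,,\qquad
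\int_\R v_\beta=\sum_{m\ge1}\beta^{2m}\int_\R\rho^{2m-2}\rho'^2\,.
\]
Altogether,
\[
\si_j^2=\frac1{2\pi}\int_\R\Big(\frac{\rho'^2}{1-\rho^2}
+\frac{\tau^2\rho'^2}{1-\tau^2\rho^2}\Big)\D u+\kappa\int_{-j}^jx^2\gamma^2(x)\D x\,.
\]

As $j\to\infty$, $\rho\to e^{-u^2/2}$ uniformly, and $\rho'$ converges uniformly and
in $L_2$. For $|u|\le1$ the integrand is bounded, since $|\rho'|\le|u|$ and
$1-\rho^2\ge cu^2$. So we may pass to the limit. Using
$\int u^2e^{-mu^2}\D u=\frac12\sqrt\pi\,m^{-3/2}$ and
$\int x^2\gamma^2=1/(4\sqrt\pi)$, we obtain \eqref{sigma}.
\end{proof}

\section{Asymptotic exponential moments}

\begin{lemma}\label{expo}
As $R\to\infty$, $p/R\to0$ and $\la\to0$,
\[
\psi(\la):=\ln\Ex\exp\la(\Phi_j-\Ex\Phi_j)=\tfrac12\la^2R\,(\si_j^2+o(1))\,.
\]
\end{lemma}

The proof combines the covariance decomposition of \cite{Ch} with Marton's
inequality \cite{Ma}. The latter says that a probability measure of relative
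entropy $\mathcal H$ with respect to a product of $N$ measures can be coupled
with this product so that the expected number of differing coordinates is at most
$\sqrt{N\mathcal H/2}$.

\begin{proof}
Write $Z=\Phi_j$ and $\boldsymbol\xi=(\xi_k)_{k\in K_j}$. For $|a|\le B$, let
$z_k(\boldsymbol\xi;a)$ be the value of $Z$ when $\xi_k$ is replaced by $a$, minus
the average of $Z$ over $\xi_k$. It does not depend on $\xi_k$. Let $\|z_k\|$ be
the supremum of $|z_k|$ over $a$, and $|z|^2=\sum\|z_k\|^2$. We first check three
properties.

\smallskip
(i) $|z|^2\le CR$ for all $\boldsymbol\xi$.

(ii) $\Ex\|z_k\|^4\le C$.

(iii) Let $\tilde{\boldsymbol\xi}$ be any random vector with $|\tilde\xi_k|\le B$,
and $d$ the number of coordinates in which it differs from $\boldsymbol\xi$. If
$\Ex d=o(R)$, then $\Ex|z(\boldsymbol\xi)-z(\tilde{\boldsymbol\xi})|^2=o(R)$.
\smallskip

By Parseval's identity, $\int(1+|W|)^2\le CR$ always. Expand $Z$ in $a-\xi_k$ to
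the second order, and subtract the average over $a$. This gives
\[
z_k(\boldsymbol\xi;a)=2\Re(a\,\partial_kZ)+Q_k+O(R^{-1/2})\,.
\]
Here $\partial_kZ$ is $a_k$ times a bounded combination of the integrals
$\int\nabla\phi(W)e^{ix_ks}\D s$. The second-order term $Q_k$ is linear in
$\nabla^2\phi(W)$, and $|Q_k|\le CR^{-1}\int|\nabla^2\phi(W)|\le C$. Now (i) follows
from Parseval's identity.

The same expansion, applied to $\partial_kZ$, gives
$\sum_l(\operatorname{osc}_l\partial_kZ)^2\le C$. Since $\nabla\phi$ is odd,
Lindeberg's method gives $\Ex\nabla\phi(W(s))=O(R^{-1/2})$, whence
$|\Ex\partial_kZ|\le C$. Thus (ii) follows from \eqref{moment}.

For (iii), bound $Q_k$ by a constant at the differing coordinates. We get
\[
|z(\boldsymbol\xi)-z(\tilde{\boldsymbol\xi})|^2\le
C\sum_{m=1,2}\int|\nabla^m\phi(W)-\nabla^m\phi(\tilde W)|^2\D s+Cd+C\,.
\]
Let $\Delta=|W-\tilde W|$, so that $\int\Delta^2\le Cd$. By \eqref{growth}, the
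integrand is at most $C(1+|W|)^2\min(1,\Delta)+C\Delta^2$. Since
$\Ex|W(s)|^4\le C$, the Cauchy--Schwarz inequality gives (iii).

Next, let $\boldsymbol\xi^u$ be obtained from $\boldsymbol\xi$ by keeping each
coordinate with probability $u$ and resampling it otherwise, independently. Put
\[
m_k(\boldsymbol\xi;a)=\int_0^1\Ex\big(z_k(\boldsymbol\xi^u;a)\bigm|\boldsymbol\xi\big)\D u\,.
\]
This function does not depend on $\xi_k$ and has mean zero in $a$. The family $m$
inherits (i) and (iii); for (iii), resample both vectors in the same way.
Differentiating $\Ex(Z(\boldsymbol\xi^u)\mid\boldsymbol\xi)$ in $u$, we get
\[
Z-\Ex Z=\sum_km_k(\boldsymbol\xi;\xi_k)\,.
\]
Let $T_k$ be the average of $m_kz_k$ over $a$ distributed like $\xi$, and
$T=\sum T_k$. Then $\Ex T=\operatorname{Var}Z$.

Let $\mathbb E_\la$ refer to the measure with density proportional to $e^{\la Z}$.
Under this measure, given the other coordinates, the distribution of $\xi_k$ is
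tilted by $e^{\la z_k}$. The tilted mean of $m_k$ vanishes at $\la=0$. Its
derivative in $\la$ equals $T_k$ at $0$ and is always bounded by
$\|m_k\|\|z_k\|$. Its second derivative is bounded by $C\|m_k\|\|z_k\|^2$.
Therefore
\begin{equation}\label{tilt}
\begin{gathered}
\psi'(\la)=\mathbb E_\la(Z-\Ex Z)=\la\,\mathbb E_\la T+O(|\la|)\,\mathbb E_\la T'\,,\\
T'=\sum_k\|m_k\|\|z_k\|\min(1,|\la|\|z_k\|)\,.
\end{gathered}
\end{equation}

By (i), $|\psi'(\la)|\le C|\la|R$. Since $\psi\ge0$, the relative entropy
$\la\psi'-\psi$ of the tilted measure is at most $C\la^2R$. Marton's inequality
gives a coupling with $\Ex d\le C|\la|R=o(R)$. By (i), both $T$ and $T'$ are
Lipschitz functions of $(m,z)$ with constant $C\sqrt R$. So (iii) allows us to
replace $\mathbb E_\la$ by $\mathbb E$ in $\mathbb E_\la T$ and $\mathbb E_\la T'$,
with an error $o(R)$. By (i) and (ii),
$\Ex T'\le|\la|\,\Ex\sum\|m_k\|\|z_k\|^2\le C|\la|R$.

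Thus \eqref{tilt} becomes $\psi'(\la)=\la(\operatorname{Var}Z+o(R))$. It remains to
integrate in $\la$ and use Lemma \ref{variance}.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{B}}]
Take $p=t^2/(\si^2R)$, and let $j$ be so large that $\si_j>0$. Lemma \ref{expo}
with $\la$ proportional to $t/R$, Lemma \ref{variance} and the G\"artner--Ellis
theorem \cite[Th.~2.3.6]{DZ} give, for every $h>0$,
\[
\ln\Pr(\pm\Phi_j\ge ht)\sim-\frac{h^2t^2}{2\si_j^2R}\,.
\]
By Proposition \ref{approx}, outside an event of probability
$C\exp(-t^2/(\si^2R))$ we have $|n(R)-R^2-\Phi_j|\le(Ce^{-j}+o(1))t$, where $C$ does
not depend on $j$. For $h$ near $1$ and large $j$ this event is negligible. Let
$j\to\infty$ and $h\to1$.
\end{proof}

\section{A small deviation argument}

Here we prove the upper bound in Theorem \ref{C}. Put $w=t/R$, so that
$w\to\infty$ and $w=o(R)$. Consider
\[
M(y)=\frac1{2\pi R}\int\ln|X(s-iy)|\D s\,.
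\]
By Jensen's formula, $M$ is convex. Together with Jensen's inequality and
\eqref{chi}, it gives
\begin{equation}\label{M}
M'(0-)=\frac{n(R)-R^2}R\,,\qquad M(y)\le\chi(y)+\ln B\,.
\end{equation}
If $\pm(n(R)-R^2)\ge wR$, then $M(\pm w/2)\ge M(0)+w^2/2$, and therefore
\begin{equation}\label{low}
M(0)\le-(1-o(1))\,w^2/4\,.
\end{equation}

The next lemma estimates the probability of such an event. It may be viewed as a
quantitative, finite counterpart of the link between Szeg\H o's theorem and
predictability of finitely valued sequences; compare \cite{BSW}.

\begin{lemma}\label{predict}
Let the $\xi_k$ be independent and bounded by $B$, not necessarily identically
distributed, and let $q_k$ be defined for $\xi_k$ as $q$ is for $\xi$. Fix
$\eps\in(0,1)$ and put $v=(1-\eps)w$. If $w\to\infty$ and $w=o(R)$, then
\[
\Pr\Big(M(0)\le-\frac{w^2}4\Big)\le e^{o(Rw)}\max_S
\exp\Big(-\sum_{k\in S}q_k\Big(\frac{v^2-x_k^2}4\Big)\Big)\,,
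\]
where $S$ runs over the subsets of $\{k:|x_k|<v\}$ that omit at most $R$ indices.
The term $o(Rw)$ does not depend on the distributions.
\end{lemma}

\begin{proof}
Suppose that $M(0)\le-w^2/4$. Convexity and \eqref{M} at $y=\pm w/2$ give
$M(y)\le-(1-o(1))w^2/4$ for $|y|\le2$. For these $y$, the mean of
$\ln^+|X(s-iy)|$ over $s$ is at most $C$.

Divide $[0,2\pi R]$ into $N=\lceil R\sqrt w\rceil$ equal intervals, of length
$h\to0$. For $s,s'$ in the same interval, subharmonicity gives
\[
\ln|X(s)|\le\frac1\pi\iint_{D(s',1+h)}\ln^+|X|-\frac1\pi\iint_{D(s',1-h)}\ln^-|X|\,.
\]
Take the supremum over $s$, and average over $s'$ and over the intervals. We see
that the average of the $N$ suprema of $\ln|X|$ is at most $-(1-o(1))w^2/4$.

Let $K=\lfloor(1-\eps/2)^2w^2/4\rfloor$. It follows that there is a function $f$,
equal to a nonnegative integer on each interval, with mean exactly $K$, such that
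$e^f|X|\le\max(1,|X|)$. The number of all nonnegative integer step functions with
mean $K$ is at most $(e(K+1))^N=e^{o(Rw)}$.

Let $\sum_{l\ge0}h_le^{ils/R}$ be the outer function with modulus $e^{f(s)}$; then
$h_0=e^K$. Multiply it by $X$. The coefficient of $e^{ix_ks}$ in the product is
\[
\sum_{l=0}^kh_la_{k-l}\xi_{k-l}=e^Ka_k(\xi_k-\hat\xi_k)\,,
\]
where $\hat\xi_k$ depends only on $f$ and $\xi_0,\dots,\xi_{k-1}$. By Parseval's
identity,
\[
\sum_ke^{2K}a_k^2|\xi_k-\hat\xi_k|^2\le1+B^2\,.
\]
Put $u_k=(v^2-x_k^2)/4$. By \eqref{stirling}, eventually
$Re^{2K}a_k^2\ge(1+B^2)e^{2u_k}$ for all $|x_k|<v$. Hence
$|\xi_k-\hat\xi_k|\le e^{-u_k}$ for all these $k$, with at most $R$ exceptions.

Now fix $f$ and $S$. By successive conditioning, the probability that
$|\xi_k-\hat\xi_k|\le e^{-u_k}$ for all $k\in S$ is at most
$\exp(-\sum_{k\in S}q_k(u_k))$. There are at most $(Cw)^R=e^{o(Rw)}$ sets $S$. We sum
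over $f$ and $S$.
\end{proof}

Under \eqref{small},
\[
\sum_{|x_k|<v}q\Big(\frac{v^2-x_k^2}4\Big)\sim\theta c_\nu Rv^{1+2\nu}\,,
\]
and any $R$ terms of this sum contribute only $O(Rw^{2\nu})$. In view of
\eqref{low}, we apply Lemma \ref{predict} with $(1-\eps)w$ in place of $w$. Letting
$\eps\to0$, we get the upper bound in Theorem \ref{C}.

\section{Forcing the deviation}

Here we prove the lower bound in Theorem \ref{C}. In the Gaussian case one makes a
block of coefficients small \cite{Kr}. This is impossible for random signs, so we
make them nearly \emph{equal} instead, and use cancellation.

\begin{lemma}\label{cancel}
Let $\mathcal E(z)=\sum z^k/\sqrt{k!}$. For every $\alpha\in(0,\pi)$ there is
$c_\alpha>0$ such that $|\mathcal E(z)|e^{-|z|^2/2}\le e^{-c_\alpha|z|^2}$ for all
large $z$ with $\alpha\le|\arg z|\le\pi$.
\end{lemma}

\begin{proof}
This is classical. The function $\mathcal E$ is of order $2$ and type $1/2$. By the
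residue theorem,
\[
\mathcal E(-z)=\frac i2\int_{-1/2-i\infty}^{-1/2+i\infty}
\frac{z^u\D u}{\sqrt{\Gamma(1+u)}\,\sin\pi u}\quad\text{for }z>0\,.
\]
Since $|\Gamma(\frac12+iy)|^{-1/2}\le e^{\pi|y|/4}$, the formula extends to
$|\arg z|<3\pi/4$. Thus the indicator function of $\mathcal E$ is nonpositive at
angles $\vartheta$ with $\pi/4\le|\vartheta|\le\pi$. By trigonometric convexity
\cite[Lecture 8]{Le}, it is at most $\frac12\cos2\vartheta$ for
$|\vartheta|\le\pi/4$. The bound for $\ln|\mathcal E|$ by its indicator is uniform in
the angle, and the lemma follows.
\end{proof}

We treat the sign $+$. Fix $\eps\in(0,1/10)$ and put
\begin{gather*}
v=(1+\eps)w\,,\qquad y=-\eps w\,,\qquad\ell=vy-v^2/4\,,\\
u_k=-\tfrac14x_k^2+x_ky-\ell=\tfrac14(v-x_k)(v+x_k+4\eps w)\,.
\end{gather*}
Consider the event
\[
\mathcal A:\quad|\xi_k-\xi_*|\le e^{-u_k}\ \text{ for all $k$ with }u_k>0\,.
\]
It involves the indices with $-v-4\eps w<x_k<v$, an interval of half-length
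$(1+3\eps)w$. By \eqref{small},
\begin{equation}\label{cost}
\ln\Pr(\mathcal A)\sim-\theta c_\nu R\big((1+3\eps)w\big)^{1+2\nu}\,.
\end{equation}

First we bound $M(y)$ from above on $\mathcal A$. By \eqref{stirling},
$a_k^2e^{2x_ky}=R^{-1}\exp(2u_k+2\ell+o(w^2))$ for $|x_k|\le10w$. By log-concavity,
the remaining terms $a_k^2e^{2x_ky}$ add up to at most $e^{2\ell}$. Hence, on
$\mathcal A$,
\[
\sum_k|\xi_k-\xi_*|^2a_k^2e^{2x_ky}\le\exp(2\ell+o(w^2))\,.
\]
The left-hand side is the mean square over $s$ of $X(s-iy)-\xi_*E(s-iy)$, where
$E(s)=\sum a_ke^{ix_ks}$. Fix $\alpha>0$. If $\alpha\le s/R\le2\pi-\alpha$, then Lemma
\ref{cancel} and \eqref{chi} show that $|E(s-iy)|$ is exponentially small in $R^2$,
hence less than $e^\ell$. Apply Jensen's inequality separately to these $s$ and to
the others, using \eqref{chi} for the latter. We get
\[
M(y)\le\Big(1-\frac\alpha\pi\Big)\ell+\frac\alpha\pi\chi(y)+o(w^2)\,.
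\]
Since $\alpha$ is arbitrary, $M(y)\le\ell+o(w^2)$ on $\mathcal A$.

Next we bound $M(0)$ from below. Given $\mathcal A$, the coefficients are still
independent, and those with $x_k\ge v$ keep their distribution. Fix
$\eps'\in(0,1/3)$, and apply Lemma \ref{predict} to the conditional distribution,
with $(1+3\eps')v$ and $\eps'$ in place of $w$ and $\eps$. Each index with
$v\le x_k\le(1+\eps'/2)v$ contributes at least $\theta/2$ to the sum in that lemma.
Therefore
\[
\Pr\big(M(0)\le-(1+3\eps')^2v^2/4\bigm|\mathcal A\big)
\le\exp\big(o(Rw)-c\eps'Rw\big)\to0\,.
\]

Thus, with probability at least $\Pr(\mathcal A)/2$, convexity and \eqref{M} give
\[
\frac{n(R)-R^2}R\ge\frac{M(0)-M(y)}{\eps w}
\ge v-\frac{C\eps'}\eps\,w-o(w)\ge w\,,
\]
provided that $\eps'$ is small enough compared with $\eps^2$. By \eqref{cost}, letting
$\eps\to0$ gives the lower bound.

For the sign $-$, replace $x_k$ by $-x_k$ in the definition of $u_k$, and estimate
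$M(\eps w)$ instead of $M(-\eps w)$. The same argument gives
$M'(0-)\le(M(\eps w)-M(0))/(\eps w)\le-w$. Theorem \ref{C} is proved.

\end{document}
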